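\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[utf8]{inputenc}
\usepackage[a4paper, total={6in, 8in}]{geometry}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\wY}{\widetilde{Y}}
\newcommand{\wD}{\widetilde{\Delta}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introprop}[introthm]{Proposition}
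\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\title{The genus of the eigencurve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every irreducible component of the Coleman--Mazur eigencurve of infinite degree over weight space has infinite genus, for every prime $p$ and every tame level. For odd $p$, this covers all non-ordinary components.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The eigencurve is a $p$-adic analytic curve whose points are the overconvergent eigenforms of finite slope. It was constructed by Coleman and Mazur \cite{CM}, and by Buzzard \cite{Buz07} for all primes and tame levels. The introduction of \cite{CM} raises several questions about its global shape, concerning its holes and the number, degree and genus of its irreducible components. Diao and Liu \cite{DL} showed that there are no holes. Hattori and Newton \cite{HN} showed that a component of finite degree is finite over weight space, and such a component is ordinary whenever the halo conjecture holds (cf. \cite{BK}, \cite{LWX}, \cite{DY}). Liu, Truong, Xiao and Zhao \cite{LTXZ} determined the slopes and proved finiteness of the number of components when $p\geq 11$ and the residual representation is absolutely irreducible, and reducible and very generic at $p$. Further cases are treated by Wang \cite{Wang}.

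This paper deals with the genus, on which we have found no result in the literature. We work with Berkovich spaces over $\Cp$. The genus of a smooth affinoid curve is its first Betti number $b_1$ plus the sum of the genera of its points of type $2$. The genus of a smooth curve is the supremum of the genera of its affinoid domains. If $Y$ is a curve over the eigencurve and $B$ is a closed disc in weight space, we write $Y_B^{\leq t}$ for the locus of points of weight in $B$ and slope at most $t$.

\begin{introthm}\label{main}
Let $p$ be any prime and $N$ any tame level. Let $Y$ be the normalisation of an irreducible component of the eigencurve which has infinite degree over a component $\cW$ of weight space. Then $Y$ has infinite genus. More precisely, every neighbourhood of an integer weight in $\cW$ contains a closed disc $B$ such that
\[
\limsup_{t\to\infty}\ \frac{b_1(Y_B^{\leq t})}{t}>0 .
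\]
\end{introthm}

There is no hypothesis on the residual representation. The theorem holds for the eigencurve built from any set of Hecke operators containing $U_p$, and in particular for the spectral curve.

The proof finds more branching in $Y$ than a tree can accommodate. The slope is a harmonic function on $Y$, and we establish two further properties of it. The first is an extension statement of Riemann--Hartogs type. It says that the slope cannot become large inside a piece of $Y$ which is attached to the rest at a point of small slope.

\begin{introprop}\label{introgap}
For suitable arbitrarily small discs $B$, there is an integer $K\geq 42$ with the following property. Let $t\geq 1$ be an integer and $\Omega$ a relatively compact open subset of $Y$ lying over $B$. If every boundary point of $\Omega$ has slope at most $t$ or at least $Kt$, then no point of $\Omega$ has slope strictly between $Kt/42$ and $Kt/21$.
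\end{introprop}

To prove it, we expand the normalised eigenform in Laurent series on the supersingular annuli and view the coefficients as bounded functions on $Y$. The main work is to show that an eigenform of slope $\sigma$ has norm exponential in $\sigma$ far into these annuli, uniformly in the weight. This is a quantitative form of a principle of Buzzard and Calegari \cite{BC}, developed further in \cite{Cal} and \cite{Ye}: forms of infinite slope do not overconverge far.

The second property is that the slope cannot equal a constant $\sigma$ over a disc around an integer weight of radius much larger than $1/\sigma$. For $p>3$ this is due to Bergdall \cite{Berg}, who deduced it from the theorem of Berger, Li and Zhu \cite{BLZ} on reductions of crystalline representations. We follow his argument, with a bound on such reductions which is strong enough for every $p$.

Together, these properties force $Y$ to branch over all discs around integers, down to radius about $1/\sigma$. They also force every branch to return to the boundary of $B$ at a comparable slope. If $Y$ had few cycles, there would be at least a constant times $t\log t$ points of slope at most $t$ over that boundary, for arbitrarily large $t$. But there are only $O(t)$ of them.

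Combining Theorem \ref{main} with the results on components of finite degree quoted above gives the following.

\begin{introcor}\label{nonord}
Suppose that $p$ is odd, or that $(p,N)=(2,1)$. Then the normalisation of every non-ordinary irreducible component of the eigencurve has infinite genus. In particular, it is not isomorphic to an analytic domain in a smooth algebraic curve.
\end{introcor}

\subsection*{Outline}
Section 2 contains three lemmas on analytic curves, and Section 3 sets up overconvergent forms and the eigencurve. In Section 4, we bound $U_p$ from below. Section 5 deduces Proposition \ref{introgap}, and Section 6 treats families of constant slope. The last section counts cycles and proves Theorem \ref{main} and Corollary \ref{nonord}.

\subsection*{Notation}
We normalise $v(p)=1$ and $|x|=p^{-v(x)}$, and $\log$ is the real logarithm in base $p$. The eigencurve is reduced and taken over $\Cp$. Since Eisenstein components are ordinary, we only consider its cuspidal part. We write $\kappa$ for the weight map, $a$ for the $U_p$-eigenvalue and $\sigma=v(a)\geq 0$ for the slope. If $|u-1|\leq p^{-2}$ and $|s|\leq 1$, then $u^s$ is defined by the binomial series, and $|u^s-1|\leq|u-1|$.

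\section{Functions on analytic curves}

This section collects the facts about curves that we need. Smooth curves are always separated and without boundary.

We use the following consequences of semistable reduction (cf. \cite{BPR}, \cite{Duc}). Let $U$ be an affinoid domain in a smooth curve. Any finite set of points of $U$ of type $2$ or $3$ lies in a \emph{skeleton}. This is a finite graph $\Gamma\subseteq U$ containing the Shilov boundary, whose complement is a disjoint union of open discs, each attached to $\Gamma$ at one point. The space $U$ deformation retracts onto $\Gamma$, and every arc in $U$ with endpoints in $\Gamma$ lies in $\Gamma$. If $U$ is connected and $g\neq 0$ is a function on $U$, then $\log|g|$ is convex on each edge of $\Gamma$. At a vertex outside the Shilov boundary, its outgoing derivatives along $\Gamma$ have nonnegative sum. Finally, a nowhere constant morphism of smooth curves is open, and it maps the branches at a point onto the branches at its image.

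\begin{lem}\label{max}
Let $\Omega$ be a relatively compact open subset of a connected noncompact smooth curve, and $g$ a function on an analytic domain containing $\overline{\Omega}$. Then $\sup_\Omega|g|\leq\sup_{\partial\Omega}|g|$.
\end{lem}

\begin{proof}
We may assume that $\Omega$ is connected. Its boundary is nonempty, so we may also assume that $g$ is not constant on $\Omega$. Then $g(\Omega)$ is open in the affine line and $g(\overline\Omega)$ is compact. For $y\in\Omega$, the ray from $g(y)$ to infinity has a last point in $g(\overline\Omega)$, which must lie in $g(\partial\Omega)$. The absolute value of the coordinate does not decrease along this ray.
\end{proof}

\begin{lem}\label{twoconst}
Let $\xi,\xi'$ be points of type $2$ or $3$ on a connected smooth curve. There are an affinoid domain $V$ and $\theta\in(0,1]$ such that $|g(\xi')|\leq|g(\xi)|^{\theta}\,\|g\|_V^{1-\theta}$ for every function $g$ on the curve.
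\end{lem}

\begin{proof}
Choose a connected $V$ whose interior contains an arc from $\xi'$ to $\xi$, and a skeleton having $\xi$ and $\xi'$ among its vertices. For $g\neq0$, the function $u=\log\|g\|_V-\log|g|$ is nonnegative, and concave on edges. At a vertex $y$ of the arc, its outgoing derivative along an edge of length $\ell$ is therefore at least $-u(y)/\ell$. These derivatives have sum at most $0$, so each is bounded above by a constant times $u(y)$. By concavity, so is the value of $u$ at any adjacent vertex. Following the arc, we obtain $\theta u(\xi)\leq u(\xi')$ with $\theta$ independent of $g$.
\end{proof}

\begin{lem}\label{meanvalue}
Let $\xi$ be a point of type $3$ on a smooth curve, fixed by an automorphism $\tau$ of order $p$. Let $h$ be an \'etale coordinate near $\xi$. Then $\delta=d/dh$ extends to a bounded derivation of $\cH(\xi)$, and there is a constant $C_\xi$ such that $|\tau g-g|\leq C_\xi|\delta g|$ for all $g\in\cH(\xi)$.
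\end{lem}

\begin{proof}
Let $z$ be a coordinate on an annulus around $\xi$. The field $\cH(\xi)$ consists of the series $g=\sum_{j\in\ZZ}g_jz^j$ converging at the radius $|z(\xi)|\notin|\Cp^\times|$, and $\delta$ is a nonzero multiple of $z\,d/dz$. Write $\tau z=\gamma z$, with $|\gamma|=1$. The residue field of $\cH(\xi)$ is $\overline{\FF}_p$ and $\prod_{j=0}^{p-1}\tau^j\gamma=1$, so $|\gamma-1|<1$. It follows that $|\gamma^j-1|\leq C|j|$ for some $C$ and all $j\in\ZZ$, where $|j|$ is the $p$-adic absolute value. Hence $|\tau g-g|\leq C\max_j|jg_jz^j|=C|z\,dg/dz|$.
\end{proof}

\section{Overconvergent forms near an integer weight}

We now describe the eigencurve over a small disc, using Coleman's twist by an Eisenstein series. From here on, $Y$ is as in Theorem \ref{main}.

Fix a multiple $N'\geq5$ of $N$ prime to $p$, and regard forms of tame level $N$ as forms of tame level $N'$. Let $X$ be the analytification of $X_1(N')$, and $\omega$ the Hodge bundle with its integral metric. Write $r(A)\in[0,1]$ for the truncated valuation of the Hasse invariant of an elliptic curve $A$, and $X(\rho)$ for the locus $r\leq\rho$. Number the supersingular residue discs by $i=1,\dots,S$. On each, choose a parameter $h_i$ with $r=\min(v(h_i),1)$ and an integral generator $\eta_i$ of $\omega$, defined over a finite extension of $\QQ_p$.

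We recall the following from the theory of the canonical subgroup (cf. \cite[Chapter 3]{Katz}, \cite[\S\S3--4]{Buz03}). Here $D\subseteq A$ is a subgroup of order $p$.
\begin{enumerate}
\item If $r(A)<p/(p+1)$, then $A$ has a canonical subgroup $H$, and $r(A/D)=r(A)/p$ for $D\neq H$. Moreover $r(A/H)=pr(A)$ if $r(A)<1/(p+1)$, and $r(A/H)=1-r(A)$ if $r(A)>1/(p+1)$.
\item If $r(A)\geq p/(p+1)$, then $r(A/D)=1/(p+1)$ for all $D$.
\item The covering of the disc $\{v(h_i)>1/2\}$ which classifies the subgroups $D$ is an annulus. In particular, it is connected.
\end{enumerate}
We set $\rho_1=4/7$ and $\rho_2=3/5$, so that $1/2<\rho_1<\rho_2<p/(p+1)$ for every $p$.

The neighbourhood given in Theorem \ref{main} contains a \emph{negative} integer weight $k_0$ in its interior, which we fix. Let $M(\rho)=H^0(X(\rho),\omega^{k_0})$, with supremum norm $\|\cdot\|_\rho$. By the $q$-expansion principle, $\|f\|_0$ is the supremum of the absolute values of the Fourier coefficients of $f$. For $f\in M(\rho)$ with $0<\rho<1$, write $f=\sum_{n\in\ZZ}b_{i,n}(f)h_i^{-n}\eta_i^{k_0}$ on the $i$-th supersingular annulus. Then
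\begin{equation}\label{norm}
\|f\|_{\rho'}=\max_{i,\ n\geq1}|b_{i,n}(f)|\,p^{n\rho'}\qquad(0\leq\rho'\leq\rho).
\end{equation}
Indeed, if $\|f\|_0=1$, then all $|b_{i,n}(f)|$ are at most $1$, and $f$ reduces to a nonzero rational section of $\omega^{k_0}$, regular away from the supersingular points. This section has a pole because $k_0<0$. That gives the case $\rho'=0$, and the general case follows by computing the norm on each annulus. In particular, $\log\|f\|_{\rho'}$ is convex in $\rho'$.

Let $d=4$ if $p=2$, $d=6$ if $p=3$, and $d=p-1$ otherwise. Let $E_d$ be the normalised Eisenstein series of weight $d$ and level one, and let $e_d=E_d(q)/E_d(q^p)$.

\begin{lem}\label{eis}
The function $e_d$ is analytic on $X(\rho_2/p)$ and satisfies $\|e_d-1\|_{\rho_2/p}<1$.
\end{lem}

\begin{proof}
We first check that $E_d$ has no zero on $X(\rho_2)$. For $p\geq5$, it lifts the Hasse invariant. For $p=2,3$ we use the usual invariants of a Weierstrass equation. If $p=2$, then $a_1$ lifts the Hasse invariant and $E_4\equiv a_1^4\bmod 8$, while $4\rho_2<3$. If $p=3$, then $b_2$ lifts it and $E_6=b_2^3-36b_2b_4+216b_6$, where the first term dominates.

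Thus $e_d$ is a unit on $X(\rho_2/p)$, and it is congruent to $1$ modulo $p$ on $X(0)$. A unit on an annulus has a single strictly dominant monomial. On each supersingular annulus this must be the constant term, and that term is congruent to $1$.
\end{proof}

For a large integer $m$, put $\mu=dp^m$, $E=E_d^{p^m}$ and $e=e_d^{p^m}$. We require $\|e-1\|_{\rho_2/p}\leq p^{-2}$, and we shall impose one more lower bound on $m$ in Section 4. The characters $x\mapsto x^{k_0}(x^{\mu})^s$ of $\ZZ_p^\times$ identify the disc $\{|s|\leq p\}$ with a closed disc in $\cW$. We put
\[
B=\{|s|\leq1\}\subseteq\cW .
\]
It lies in the given neighbourhood once $m$ is large. The point $s\in\ZZ$ is the integer weight $k_0+\mu s$.

For $s\in B(\Cp)$, the overconvergent forms of weight $s$ and tame level $N'$ are the $q$-expansions $E^sf$ with $f\in\bigcup_{\rho>0}M(\rho)$ (cf. \cite[Part B]{Col97}, \cite[\S2]{CM}). We have $U_p(E^sf)=E^s\,U_sf$, where $U_sf=U_p(e^sf)$. In terms of the isogenies $\pi_D\colon A\to A/D$, this reads
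\begin{equation}\label{Uformula}
(U_sf)(A)=\frac1p\sum_{D\neq H}\Bigl(\frac{\pi_D^*E(A/D)}{E(A)}\Bigr)^{s}\pi_D^*f(A/D),
\end{equation}
the fraction being equal to $e(A/D)$. So $U_s$ maps $M(\rho)$ to $M(p\rho)$ for $0<\rho\leq\rho_2/p$, with norm at most $p^{c_0}$, where $c_0=1-k_0$. By iteration, every generalised eigenvector of finite slope lies in $M(\rho_2)$.

\begin{lem}\label{upper}
If $f$ is an eigenvector of $U_s$ of slope $\sigma$ and $\|f\|_0=1$, then $\log\|f\|_{\rho_2}\leq2(\sigma+c_0)$.
\end{lem}

\begin{proof}
We have $\log\|f\|_{\rho_2}\leq\sigma+c_0+\log\|f\|_{\rho_2/p}$. By convexity, the last term is at most $\frac1p\log\|f\|_{\rho_2}$.
\end{proof}

We use the following standard properties of the eigencurve (cf. \cite{CM}, \cite{Buz07}, \cite[\S4]{Con}, \cite[\S3]{HN}). The curve $Y$ is smooth and connected, $\kappa$ is not constant, and $(\kappa,a)\colon Y\to\cW\times\mathbb{G}_m$ is finite. Hence $Y_B^{\leq t}$ is affinoid for rational $t$. The pair $(\kappa,a^{-1})$ maps $Y$ onto the zero locus of a Fredholm series $Q=1+\sum_{n\geq1}Q_nZ^n$, whose coefficients are bounded by $1$ on $\cW$. To say that $Y$ has infinite degree means that $Q$ is not a polynomial.

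We also fix a finite surjection $\wY\to Y$ from the normalisation of a component of the eigencurve built from \emph{all} Hecke operators. The semisimplified residual Galois representation is constant on $\wY$. Each $z\in\wY(\Cp)$ gives a normalised cuspidal eigenform, whose Fourier coefficients are analytic in $z$ and bounded by $1$. If $z$ has weight $s\in B$, we write this form as $E^sf_z$. Then $\|f_z\|_0=1$, and the Fourier coefficients of $f_z$ are again analytic in $z$.

The next estimate is of the kind proved by Wan \cite{Wan}.

\begin{lem}\label{count}
There is a constant $c_1$ such that, for every $x\in B$ of type $2$ and every $t\geq1$, at most $c_1t$ points of $Y$ over $x$ have slope at most $t$.
\end{lem}

\begin{proof}
Choose $t'\in(t,t+1)$ which is not a slope of $U_p$ at $x$. Near $x$, the forms of slope at most $t'$ make up a vector bundle, and the number of points in question is at most its rank. So it is enough to bound, for $s\in B(\Cp)$, the dimension $n$ of the subspace $V\subseteq M(\rho_2)$ of slope at most $t'$.

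The subspace of $V$ on which $b_{i,j}=0$ for all $i$ and all $1\leq j\leq l$ has codimension at most $Sl$. By \eqref{norm}, its elements satisfy
\[
\|U_sf\|_{\rho_2}\leq p^{c_0}\|f\|_{\rho_2/p}\leq p^{c_0-l\rho_2/2}\|f\|_{\rho_2}.
\]
Computing $\det(U_s|V)$ in almost orthogonal bases adapted to these subspaces, we find
\[
t'n\geq v(\det(U_s|V))\geq\sum_{j=1}^{n}\Bigl(\frac{\rho_2}{2}\Bigl(\frac jS-1\Bigr)-c_0\Bigr).
\]
Hence $n=O(t')$, uniformly in $s$.
\end{proof}

\section{A lower bound for $U_p$}

The purpose of this section is to prove the following inequality.

\begin{prop}\label{lower}
If $m$ is large enough, there is a constant $c$ such that
\[
\log\|U_sf\|_{\rho_1}\geq-c\,(1+\log\|f\|_{\rho_1})
\]
for all $s\in B(\Cp)$ and all $f\in M(\rho_1)$ with $\|f\|_0=1$.
\end{prop}

In integer weight, one shows that $U_p$ is injective by comparing the $p+1$ subgroups of an elliptic curve with no canonical subgroup, as in \cite{BC} and \cite{Cal}. The powers in \eqref{Uformula} need not converge at such a curve. We get around this by working with their logarithmic derivatives, which are meromorphic everywhere.

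Fix an irrational number $r_0\in(1/2,\rho_1)$. Consider one supersingular disc, and drop the index $i$. Let $\Delta=\{v(h)>1/2\}$, and let $\wD\to\Delta$ classify bases of $A[p]$ with a fixed Weil pairing. This is a finite \'etale covering with group $G=\SL_2(\FF_p)$, over which the subgroups $D$ are indexed by $\mathbb{P}^1(\FF_p)$. There is a unique point of $\Delta$ with $v(h)=r_0$, and it has type $3$. Choose $\xi\in\wD$ over it at which the canonical subgroup has index $\infty$. Let $\tau\in G$ be the unipotent element $D\mapsto D+1$.

\begin{lem}\label{geom}
The element $\tau$ fixes $\xi$, and $\wD$ is connected.
\end{lem}

\begin{proof}
The point below $\xi$ has value group $\QQ+\ZZ r_0$. The value group of $\xi$ contains $r(A/D)=r_0/p$, where $D\neq\infty$. So the stabiliser of $\xi$ has order divisible by $p$. It fixes $\infty$, and therefore contains $\tau$. By (3), the stabiliser of the connected component of $\xi$ is transitive on $\mathbb{P}^1(\FF_p)$. It thus contains all the Sylow $p$-subgroups of $G$, and these generate $G$.
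\end{proof}

The derivation $\delta=d/dh$ on $\wD$ commutes with $G$. For $f\in M(\rho_1)$ and $D\in\mathbb{P}^1(\FF_p)$, put
\[
f_D=\frac{\pi_D^*f(A/D)}{\eta^{k_0}},\qquad u_D=\frac{\pi_D^*E(A/D)}{E(A)} .
\]
By (1) and (2), we have $r(A/D)\leq1/2$ throughout $\wD$. So $f_D$ is analytic on $\wD$ and bounded by $p^{-k_0}\|f\|_{\rho_1}$. The $u_D$ are nonzero meromorphic functions. For $g\in G$, we have $gf_D=f_{gD}$ and $gu_D=u_{gD}$.

Each $u_D$ is the $p^m$-th power of a function independent of $m$. We may therefore fix $m$ so large that, for every supersingular disc, the following hold at $\xi$:
\begin{equation}\label{small}
|u_D-1|\leq p^{-2}\quad(D\neq\infty),\qquad C_\xi\,|\delta u_D/u_D|\leq p^{-2}\quad(\text{all }D).
\end{equation}
Here $C_\xi$ is the constant of Lemma \ref{meanvalue}.

\begin{proof}[Proof of Proposition \ref{lower}]
Suppose that no constant works. Then there are sequences $s_\nu$ and $f_\nu$ with $\|f_\nu\|_0=1$ and
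\begin{equation}\label{bad}
\log\|U_{s_\nu}f_\nu\|_{\rho_1}\leq-\nu n_\nu,\qquad\text{where } n_\nu=1+\log\|f_\nu\|_{\rho_1}\geq1 .
\end{equation}
By \eqref{norm}, each $f_\nu$ has norm at least $1$ at the point $v(h_i)=r_0/p$ of some supersingular disc. That point is the image of $\xi$ under $A\mapsto A/D$, for $D\neq\infty$ and a suitable choice of the disc containing $\Delta$. After passing to a subsequence, we may fix this disc. Since $k_0<0$, we then have $|f_{\nu,D}(\xi)|\geq1$ for all $\nu$ and all $D\neq\infty$.

\begin{description}[style=unboxed,leftmargin=0cm]
\item[Step 1] We turn \eqref{bad} into an exact relation, by means of an asymptotic field in the sense of Robinson \cite{LR}. Fix a nonprincipal ultrafilter on the indices $\nu$, to which the words ``almost all'' will refer. Call a sequence $(g_\nu)$ in $\cH(\xi)$ \emph{moderate} if, for some $C$, we have $\log|g_\nu|\leq Cn_\nu$ for almost all $\nu$. Call it \emph{negligible} if, for every $C$, we have $\log|g_\nu|\leq-Cn_\nu$ for almost all $\nu$. The moderate sequences modulo the negligible ones form a field $\cL\supseteq\Cp$, on which $\delta$ and $\tau$ act. By Lemma \ref{meanvalue},
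\begin{equation}\label{constants}
\delta g=0\ \Longrightarrow\ \tau g=g\qquad(g\in\cL).
\end{equation}

Consider the ring of sequences of analytic functions on $\wD$ whose supremum norms are moderate on every affinoid domain. It is stable under $\delta$ and $G$, and evaluation at $\xi$ maps it to $\cL$. By Lemmas \ref{twoconst} and \ref{geom}, a sequence in this ring which is negligible at $\xi$ is negligible at every $G$-translate of $\xi$. So the kernel of evaluation is stable under $G$. Let $\cK\subseteq\cL$ be the fraction field of the image. Then $G$ acts on $\cK$, commuting with $\delta$ and compatibly with the action of $\tau$ on $\cL$.

Write $s$ and $f_D$ for the classes of $(s_\nu)$ and $(f_{\nu,D})$ in $\cK$. The $f_D$ are nonzero for $D\neq\infty$, and so $f_\infty$ is nonzero too. For $D\in\mathbb{P}^1(\FF_p)$, set
\[
\lambda_D=\frac{\delta f_D}{f_D}+s\,\frac{\delta u_D}{u_D}\in\cK,
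\]
so that $g\lambda_D=\lambda_{gD}$. For $D\in\FF_p$, set $y_D=u_D^sf_D\in\cL^\times$. Then $\delta y_D=\lambda_Dy_D$ and $\tau y_D=y_{D+1}$. As $r_0<\rho_1$, formulas \eqref{Uformula} and \eqref{bad} give
\begin{equation}\label{relation}
\sum_{D\in\FF_p}y_D=0 .
\end{equation}

\item[Step 2] We claim that some $x\in\cK^\times$ satisfies $\delta x/x=\lambda_0-\lambda_\infty$. This is the usual argument for linear independence of exponentials. By \eqref{relation}, the $y_D$ are linearly dependent over $\cK$. Take a nontrivial relation $\sum\alpha_Dy_D=0$ with as few terms as possible. It has at least two terms. Applying $\delta$ and using minimality, we see that $\delta\alpha_D/\alpha_D+\lambda_D$ is the same for all $D$ which occur. So $\lambda_D-\lambda_{D'}$ is the logarithmic derivative of an element of $\cK^\times$ for some $D\neq D'$. The claim follows because $G$ is doubly transitive on $\mathbb{P}^1(\FF_p)$.

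\item[Step 3] We show that $\Tr x=0$, where $\Tr=\sum_{j\in\FF_p}\tau^j$. The elements $\tau x/x$ and $y_1/y_0$ both have logarithmic derivative $\lambda_1-\lambda_0$. Hence $\tau x/x=\zeta\,y_1/y_0$ with $\delta\zeta=0$. By \eqref{constants}, $\zeta$ is fixed by $\tau$. Taking the product over the powers of $\tau$ gives $\zeta^p=1$, so $\zeta\in\Cp$.

Put $x'=xf_\infty/f_0$. Then
\[
\frac{\delta x'}{x'}=s\Bigl(\frac{\delta u_0}{u_0}-\frac{\delta u_\infty}{u_\infty}\Bigr),\qquad\frac{\tau x'}{x'}=\zeta\,(u_1/u_0)^s .
\]
Choose a sequence $(x'_\nu)$ representing $x'$. A negligible sequence is smaller than any given positive number for almost all $\nu$. So the first identity, \eqref{small} and Lemma \ref{meanvalue} give $|\tau x'_\nu/x'_\nu-1|\leq p^{-2}$ for almost all $\nu$. The second identity and \eqref{small} now give $|\zeta-1|\leq p^{-2}$, which forces $\zeta=1$. Therefore $\tau^Dx/x=y_D/y_0$ for all $D\in\FF_p$, and \eqref{relation} becomes $\Tr x=0$.

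\item[Step 4] Let $w\in G$ exchange $0$ and $\infty$. For $D\in\FF_p$, the element $x\cdot w(\tau^Dx)$ of $\cK^\times$ has logarithmic derivative
\[
(\lambda_0-\lambda_\infty)+(\lambda_{wD}-\lambda_0)=\lambda_{wD}-\lambda_\infty .
\]
For $D=0$, it is thus a nonzero element $\gamma_0$ with $\delta\gamma_0=0$. For $D\neq0$, it equals $\gamma_D\,\tau^{wD}x$ with $\delta\gamma_D=0$. All the $\gamma_D$ are fixed by $\tau$, by \eqref{constants}. Using Step 3 twice, we obtain
\[
0=\Tr\bigl(x\cdot w(\Tr x)\bigr)=p\gamma_0+\sum_{D\neq0}\gamma_D\Tr x=p\gamma_0 .
\]
This is impossible, since $\cK$ has characteristic zero.\qedhere
\end{description}
\end{proof}

From now on $m$, and hence $B$, is fixed. Lemma \ref{upper} and Proposition \ref{lower} give the following comparison.

\begin{cor}\label{compare}
There is a positive integer $c_2$ such that, for all $z\in\wY(\Cp)$ over $B$,
\[
\log\|f_z\|_{\rho_2}\leq c_2(\sigma(z)+1)\qquad\text{and}\qquad\sigma(z)\leq c_2(\log\|f_z\|_{\rho_1}+1).
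\]
\end{cor}

\section{A maximum principle for slopes}

We prove Proposition \ref{introgap} by applying Lemma \ref{max} to the Laurent coefficients of $f_z$. We must first see that they vary analytically. Write $\wY_B$ for the part of $\wY$ over $B$.

\begin{lem}\label{laurent}
For every $i$ and every $n\geq1$, the map $z\mapsto b_{i,n}(f_z)$ is an analytic function $b_{i,n}$ on $\wY_B$. At every point of $\wY_B$, it satisfies
\[
\log|b_{i,n}|\leq\min\bigl(0,\ c_2(\sigma+1)-n\rho_2\bigr).
\]
\end{lem}

\begin{proof}
Work on one of the affinoids $\wY_B^{\leq t}$. On it, $\|f_z\|_{\rho_2}$ is bounded. Restriction from $X(\rho_2)$ to $X(0)$ is a compact operator with dense image. Both it and the functional $b_{i,n}$ are defined over a finite extension $L$ of $\QQ_p$. Given $\varepsilon>0$, there is thus a finite-dimensional subspace $M'\subseteq M(\rho_2)$, defined over $L$, such that every $f_z$ lies within $\varepsilon$ of $M'$ for the norm $\|\cdot\|_0$.

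As $L$ is discretely valued, finitely many Fourier coefficients embed $M'$ isometrically in a finite-dimensional coordinate space. By \eqref{norm}, $b_{i,n}$ has norm at most $1$. So it agrees on $M'$ with an integral linear combination of these coefficients. That combination, evaluated on $f_z$, is analytic in $z$ and differs from $b_{i,n}(f_z)$ by at most $\varepsilon$. Hence $b_{i,n}$ is a uniform limit of analytic functions.

At $\Cp$-points, the inequality follows from \eqref{norm} and Corollary \ref{compare}. These points are dense.
\end{proof}

\begin{proof}[Proof of Proposition \ref{introgap}]
Take $K=42(2c_2^2+c_2)$ and put $T=Kt$. Passing to the preimage of $\Omega$, we may replace $Y$ by $\wY$. For $n\geq1$, let $L_n=\max(0,\,n\rho_2-c_2(t+1))$. We claim that
\begin{equation}\label{interp}
\log|b_{i,n}|\leq-L_n(1-\sigma/T)
\end{equation}
on $\Omega$. On $\partial\Omega$, this follows from Lemma \ref{laurent}: the left side is at most $-L_n$ where $\sigma\leq t$, and at most $0$ where $\sigma\geq T$. The inequality can be written as $\log|b_{i,n}|+(L_n/T)\log|a|\leq-L_n$, and $L_n/T$ is rational. So Lemma \ref{max}, applied to a monomial in $b_{i,n}$ and $a$, extends it to $\Omega$.

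Let $z\in\Omega$ be a $\Cp$-point with $\sigma(z)<T/21$. Since $\rho_1=\frac{20}{21}\rho_2$, inequality \eqref{interp} gives
\[
\log|b_{i,n}(z)|\leq-\tfrac{20}{21}L_n\leq c_2(t+1)-n\rho_1
\]
for all $i$ and $n\geq 1$. By \eqref{norm}, we get $\log\|f_z\|_{\rho_1}\leq c_2(t+1)$. Corollary \ref{compare} now yields $\sigma(z)\leq(2c_2^2+c_2)t=T/42$. The open subset of $\Omega$ where $T/42<\sigma<T/21$ therefore has no $\Cp$-point, and so it is empty.
\end{proof}

\section{Families of constant slope}

In this section, we show that a family of large constant slope misses some integer weights. The local input is the lemma below. Its threshold is the one suggested by Gouv\^ea's computations \cite{Gou}. Versions with a threshold of about $n/(p-1)$ and $n/p$ are proved in \cite{BLZ} and \cite{BL}, and \cite{LTXZ} reaches $n/(p+1)$ for $p\geq11$ and very generic reducible reductions. The result of Bergdall and Levin \cite{BL} would be enough for us when $p$ is odd, but not when $p=2$, so we give a proof for all $p$. Let $\omega_2$ be a fundamental character of level two.

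\begin{lem}\label{reduction}
Let $V$ be a two-dimensional crystalline representation of $G_{\QQ_p}$ over a finite extension $L/\QQ_p$. Suppose that the filtration on $\bD=D_{\mathrm{cris}}(V^*)$ has jumps $0$ and $n\geq1$, and that the trace $\alpha$ of $\varphi$ on $\bD$ satisfies $v(\alpha)>n/(p+1)$. Then inertia acts on the semisimplified reduction of $V$ through $\omega_2^{n}\oplus\omega_2^{pn}$.
\end{lem}

We use the rings of Fargues and Fontaine \cite{FF} attached to $\Cp^\flat$. For $r>0$, put $v_r(\sum p^j[x_j])=\inf_j(j+rv(x_j))$, so that $v_r\circ\varphi=v_{pr}$. For a compact interval $I$, let $\bB_I$ be the completion for the norm $|\cdot|_I=\max_{r\in I}p^{-v_r}$, and let $\bB=\varprojlim\bB_I$. The point $\infty$ defined by Fontaine's map $\theta$ has radius $1$.

We have $\bB^{\varphi^2=1}=\QQ_{p^2}$. The Lubin--Tate period $\bt\in\bB$ of $(\QQ_{p^2},p)$ satisfies $\varphi^2\bt=p\bt$, and its zeros are the points $\varphi^{2j}(\infty)$, all simple. Inertia acts on $\bt$ through a character $\chi$ with values in $\ZZ_{p^2}^\times$ which lifts $\omega_2$. Since $\bt$ has no zeros of radius in $(1,p^2)$, the function $v_r(\bt)$ is affine on $[1,p^2]$. It increases by $1$ over this interval, so
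\begin{equation}\label{period}
v_1(\varphi\bt/\bt)=v_p(\bt)-v_1(\bt)=\frac{p-1}{p^2-1}=\frac1{p+1}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{reduction}]
Let $I=[1/p,p]$ and $J=\{1\}$, and consider $\Lambda=\varphi-\varphi^{-1}\colon\bB_I\to\bB_J$. The $\varphi^2$-translates of an element of its kernel glue to an element of $\bB^{\varphi^2=1}$. So $\ker\Lambda=\QQ_{p^2}$.

We claim that every $b\in\bB_J$ has a preimage $y$ with $|y|_I\leq|b|_J$. Given $x\in\Cp^\flat$, the equation $y^p-y^{1/p}=x$ has a solution with $\max(|y|^p,|y|^{1/p})=|x|$. Then $|[y]|_I=|x|$, and $\Lambda[y]-[x]$ lies in $p[x]W(\mathcal{O}_{\Cp^\flat})$. Applying this to each term of a Teichm\"uller expansion, we obtain the claim by successive approximation. Both statements about $\Lambda$ extend to $L\otimes_{\QQ_p}\bB_I$ with the tensor product norm.

After enlarging $L$ and making an unramified twist, we may assume that $\varphi$ has determinant $-p^n$ on $\bD$. The line $\Fil^n\bD$ is not stable under $\varphi$, since weak admissibility would otherwise force $v(\alpha)\leq0$. The representation $V$ is the space of $L$-linear maps $\bD\to L\otimes\bB$ compatible with $\varphi$ and with the filtrations at $\infty$. (No poles along $\varphi^{\ZZ}(\infty)$ can occur, because $\bD=\Fil^0\bD$.) Evaluation on a generator of $\Fil^n\bD$ thus embeds $V$ equivariantly in $L\otimes\bB$. Each $x$ in the image vanishes to order at least $n$ at $\infty$ and satisfies
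\[
\varphi x-\alpha x-p^n\varphi^{-1}x=0 .
\]

The only zero of $\bt$ with radius in $I$ is $\infty$, so $x=\bt^ny$ with $y\in L\otimes\bB_I$. Also $p\varphi^{-1}\bt=\varphi\bt$ is a unit in $\bB_J$. The equation becomes
\[
\Lambda y=\alpha\,(\bt/\varphi\bt)^n\,y .
\]
By \eqref{period} and the hypothesis on $\alpha$, we have $|\Lambda y|_J<|y|_I$ if $y\neq0$. Hence there is $y_0\in L\otimes\QQ_{p^2}$ with $|y-y_0|_I<|y|_I$.

It follows that $x\mapsto|y|_I$ is a Galois-invariant norm on $V$ with values in $|L|$. Moreover, $x\mapsto y_0$ induces an injection from the reduction of its unit ball into $k_L\otimes\FF_{p^2}$, where $k_L$ is the residue field of $L$. This is an isomorphism for dimension reasons. An element $g$ of inertia fixes $y_0$ and sends $x$ to $\bt^n\chi(g)^ng(y)$. So it acts on $k_L\otimes\FF_{p^2}$ as multiplication by $1\otimes\omega_2(g)^n$, which has the stated eigenvalues.
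\end{proof}

The following consequence is obtained by Bergdall's method \cite{Berg}.

\begin{prop}\label{noconstant}
Put $c_3=2p(p+1)\mu$. Let $j\geq0$, and let $\Omega$ be a subset of $Y$ on which the slope is a constant $\sigma\geq c_3p^j$. Then $\kappa(\Omega)$ does not contain all the integers $s\in B$ of a residue class modulo $p^{j+1}$.
\end{prop}

\begin{proof}
Suppose that it does, and consider an integer $s$ in the class for which $k=k_0+\mu s$ satisfies
\begin{equation}\label{range}
2\sigma+2<k<(p+1)\sigma+1 .
\end{equation}
Lift a point of $\Omega$ over $s$ to $z\in\wY$. Since $\sigma<k-1$, Coleman's theorem \cite{Col96}, \cite{ColHL} shows that $z$ is classical of level $\Gamma_1(N)\cap\Gamma_0(p)$. Since $0<\sigma<(k-2)/2$, it is cuspidal and old at $p$. Its Galois representation is therefore crystalline at $p$, with Hodge--Tate weights $0$ and $k-1$, and the eigenvalues of $\varphi$ have valuations $\sigma<k-1-\sigma$ (cf. \cite{Sch}). Their sum has valuation $\sigma>(k-1)/(p+1)$. By Lemma \ref{reduction}, inertia acts on the residual representation through $\omega_2^{k-1}\oplus\omega_2^{p(k-1)}$.

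The residual representation is constant on $\wY$, so these integers $k$ lie in at most two classes modulo $p^2-1$. On the other hand, the interval \eqref{range} has length at least $\sigma-1>(p+1)\mu p^{j+1}$. So it contains $p+1$ consecutive terms of our progression of weights. The common difference $\mu p^{j+1}$ is $p-1$ times a power of $p$. These terms therefore occupy $p+1\geq3$ classes modulo $p^2-1$, a contradiction.
\end{proof}

\section{Counting cycles}

We now combine Propositions \ref{introgap} and \ref{noconstant}. Put $\beta(t)=b_1(Y_B^{\leq t})$. It is a nondecreasing function of $t$, as one sees by choosing nested skeleta.

\begin{defn}
For $j\geq0$ and $l\in\ZZ/p^j\ZZ$, let $B_{j,l}\subseteq B$ be the disc $|s-l|\leq p^{-j}$, and let $x_{j,l}$ be its maximal point. A point of $Y$ has \emph{level} $j$ if it lies over some $x_{j,l}$. Let $n_j(t)$ be the number of points of level $j$ with $\sigma\leq t$, and $n_j^+(t)$ the number of those with $c_3p^j\leq\sigma\leq t$.
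\end{defn}

Lemma \ref{count} gives, for $t\geq1$,
\begin{equation}\label{trivial}
n_0(t)\leq c_1t\qquad\text{and}\qquad n_j(t)-n_j^+(t)\leq c_1c_3p^{2j}.
\end{equation}

\begin{prop}\label{branching}
For all integers $i\geq0$ and $t\geq1$, we have
\[
\sum_{j>i}n_j^+(t)\leq n_i(Kt)+2\beta(Kt).
\]
\end{prop}

\begin{proof}
Put $T=Kt$. Let $U$ be the affinoid of points of slope at most $T$ over $\bigcup_lB_{i,l}$. Call the points of level $i$ in $U$ its \emph{roots}. There are $n_i(T)$ of them. Let $y$ be one of the points counted on the left, of level $j$, and let $x=\kappa(y)$. Then $y$ is an interior point of $U$. At $x$ there are $p+1$ distinguished branches: one points outwards, and the other $p$ point to residue classes of integers modulo $p^{j+1}$. Above each of them, choose a branch at $y$.

We claim that the connected component $\Omega$ of $U\setminus\{y\}$ containing such a branch also contains a root. Suppose not. The complement of $x_{i,l}$ in $B_{i,l}$ is open in $\cW$. So $\Omega\cap\{\sigma<T\}$ is open in $Y$, and its boundary lies in $\{y\}\cup\{\sigma=T\}$. By Proposition \ref{introgap}, the slope omits the interval $(T/42,T/21)$ on $\Omega$. As $\Omega\cup\{y\}$ is connected and $\sigma(y)\leq t\leq T/42$, we get $\sigma\leq T/42$ on $\Omega$. Hence $\Omega$ is open in $Y$, with boundary $\{y\}$. Applying Lemma \ref{max} to $a$ and $a^{-1}$, we see that the slope is constant on $\Omega$, equal to $\sigma(y)\geq c_3p^j$.

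Now $\kappa(\Omega)$ is open and $\kappa(\Omega)\cup\{x\}$ is compact. So $\kappa(\Omega)$ contains the whole connected component of $\cW\setminus\{x\}$ determined by the branch. If the branch points outwards, this component contains some $x_{i,l}$, and $\Omega$ contains a root after all. Otherwise it contains a residue class of integers modulo $p^{j+1}$, contradicting Proposition \ref{noconstant}. This proves the claim.

Thus $y$ is joined to roots by $p+1\geq3$ arcs in $U$, which leave $y$ along distinct branches. Let $\Gamma$ be the union of these arcs for all the points $y$, which are finite in number. It lies in any skeleton of $Y_B^{\leq T}$ containing the roots and the points $y$. So $\Gamma$ is a finite graph with $b_1(\Gamma)\leq\beta(T)$. It has no isolated points, every vertex of valence $1$ is a root, and every $y$ has valence at least $3$. The proposition follows from the identity
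\[
\sum_{\text{vertices}}(\text{valence}-2)=2b_1(\Gamma)-2b_0(\Gamma).\qedhere
\]
\end{proof}

To use this inequality, we need many points of high level and controlled slope. This is the only place where the degree of $Y$ matters.

\begin{lem}\label{many}
There are arbitrarily large real numbers $t_0$ such that, for every $J\geq0$, at least half of the points $x_{J,l}$ lie below a point of $Y$ with slope in $[t_0,256t_0]$.
\end{lem}

\begin{proof}
For $x\in B$ of type $2$, let $\nu_n(x)$ be the ordinate at $n$ of the Newton polygon of $Q$ at $x$. Since $Q$ is not a polynomial, this is finite for all $n$. The slopes $\nu_n(x)-\nu_{n-1}(x)$ are nonnegative and nondecreasing, and they tend to infinity. Each of them is the slope of a point of $Y$ over $x$. Write $x_0$ for the maximal point of $B$, and $\nu_n=\nu_n(x_0)$.

Let $F\neq0$ be a coefficient of $Q$. It is bounded by $1$ on $\{|s|\leq p\}$, so it has at most $v(F(x_0))$ zeros $\gamma$ in $B$, counted with multiplicity. We have
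\[
v(F(x_{J,l}))=v(F(x_0))+\sum_\gamma\min(v(\gamma-l),J).
\]
The average over $l$ of each term of the sum is at most $\sum_{j\geq1}p^{-j}\leq1$. So $v(F(x_{J,l}))$ is at least $v(F(x_0))$, and its average is at most $2v(F(x_0))$. The number $\nu_n$ is a convex combination of the valuations of two coefficients at $x_0$, and the same combination at $x_{J,l}$ is an upper bound for $\nu_n(x_{J,l})$. Therefore $\nu_n(x_{J,l})\geq\nu_n$, and the average of $\nu_n(x_{J,l})$ is at most $2\nu_n$. In particular, for each $n$, we have $\nu_n(x_{J,l})\leq8\nu_n$ for at least three quarters of the $l$.

Choose $m_0$ with $\nu_{m_0}>0$, and let $m_{j+1}$ be the least index with $\nu_{m_{j+1}}\geq16\nu_{m_j}$. The gaps $m_{j+1}-m_j$ are positive integers, so there are infinitely many $j$ with $m_{j+2}-m_{j+1}\geq m_{j+1}-m_j$. For such a $j$, put $n=m_{j+1}$ and $g=m_{j+1}-m_j$. Then $\nu_{n-g}\leq\nu_n/16$ and $\nu_{n+g-1}<16\nu_n$. So at least half of the points $x=x_{J,l}$ satisfy both $\nu_{n-g}(x)\leq\nu_n/2$ and $\nu_{n+g-1}(x)\leq128\nu_n$. For these points, convexity gives
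\[
\frac{\nu_n}{2g}\leq\frac{\nu_n(x)-\nu_{n-g}(x)}{g}\leq\nu_n(x)-\nu_{n-1}(x)\leq\frac{\nu_{n+g-1}(x)-\nu_{n-1}(x)}{g}\leq\frac{128\nu_n}{g}.
\]
We take $t_0=\nu_n/2g$. This is at least $\nu_n/2n$, which tends to infinity with $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take a large $t_0$ as in Lemma \ref{many}. Let $J$ be the largest integer with $c_3p^J\leq t_0$, and let $t=\lceil256t_0\rceil$. Then
\[
n_J^+(t)\geq p^J/2\qquad\text{and}\qquad t\leq c_4p^J,\quad\text{where }c_4=257pc_3 .
\]
Suppose that $\beta(K^2t)\leq p^J/16$. For $1\leq i\leq J/3$, Proposition \ref{branching} and \eqref{trivial} give
\[
n_i^+(Kt)\geq\frac{p^J}{2}-\frac{p^J}{8}-c_1c_3p^{2J/3}\geq\frac{p^J}{4},
\]
provided that $J$ is large. We apply Proposition \ref{branching} a second time, with $i=0$ and with $Kt$ in place of $t$. This yields
\[
\Bigl\lfloor\frac J3\Bigr\rfloor\frac{p^J}{4}\leq n_0(K^2t)+2\beta(K^2t)\leq\Bigl(c_1c_4K^2+\frac18\Bigr)p^J,
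\]
which is false for large $J$. Hence $\beta(K^2t)>p^J/16\geq t/(16c_4)$ for arbitrarily large $t$. This is the asserted estimate. The genus of $Y$ is at least $\beta(t)$ for every $t$, so it is infinite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nonord}]
The degree is finite, or the component ordinary, for one version of the eigencurve if and only if it is so for the others, since the maps between them are finite. Neither property is affected by extension of scalars from $\QQ_p$ to $\Cp$. By \cite[Theorem 1.1]{HN}, a component of finite degree is finite over weight space. A component which is finite over weight space is ordinary, by \cite[\S1]{DY} when $p$ is odd, and by \cite{BK} together with Chenevier's argument recalled in \cite{HN} when $(p,N)=(2,1)$. So a non-ordinary component has infinite degree, and Theorem \ref{main} applies. Finally, an analytic domain in a smooth projective curve of genus $g$ has genus at most $g$.
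\end{proof}

\begin{rem}
The restriction on $p$ in Corollary \ref{nonord} comes only from the cited statements of the halo theorem. For $p=2$ and $N>1$, we have proved infinite genus for all components of infinite degree, but we have not shown that every non-ordinary component is of this kind.
\end{rem}

\end{document}
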